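\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Weighted harmonic sums and $x^{p}+y^{p}=Cz^{p}$]{Weighted sums of harmonic sums modulo primes and the equation $x^{p}+y^{p}=Cz^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nonzero integer $C$, we show that $x^{p}+y^{p}=Cz^{p}$ has only
trivial solutions for all primes $p$ outside a set of density zero. The proof
rests on a non-vanishing theorem for weighted sums of double harmonic sums
modulo primes, which implies that Kummer's congruences have no nontrivial
solution for all but $O(X^{15/16})$ primes $p\leq X$. We close with two conjectures.
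\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime. The multiple harmonic sum modulo $p$ attached to positive
integers $k_{1},\dots,k_{d}$ is
\[
H_{p}(k_{1},\dots,k_{d}):=\sum_{0<n_{1}<\cdots<n_{d}<p}n_{1}^{-k_{1}}\cdots n_{d}^{-k_{d}}\in\mathbb{F}_{p}.
\]
Hirose, Murahara and Saito \cite{HMS} proved that the sum of
$2^{k_{i}}H_{p}(k_{1},\dots,k_{d})$ over $k_{1}+\cdots+k_{d}=k$ is zero when $d$
is odd and $p>k+1$. The first weighted sum that their formula leaves out is
\[
W_{p}(k):=\sum_{\substack{k_{1},k_{2}\geq1\\ k_{1}+k_{2}=k}}2^{k_{2}}H_{p}(k_{1},k_{2}).
\]
Let $B_{n}$ be the Bernoulli numbers. The classical evaluation
$H_{p}(k_{1},k_{2})=\frac{(-1)^{k_{2}}}{k}\binom{k}{k_{2}}B_{p-k}$ (see \cite{Hoffman}) gives
\begin{equation}
W_{p}(k)=\frac{2^{k}-2}{k}B_{p-k}\qquad(k\text{ odd},\ 3\leq k\leq p-2).\label{eq:W}
\end{equation}
Showing that these residues are nonzero is a basic problem on finite multiple
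zeta values. It is also a much older problem, because they are the coefficients
in Kummer's criterion for Fermat's equation. We prove enough non-vanishing to
obtain the following main theorem.

\begin{thm}[Fermat's equation with a coefficient, for almost all exponents]\label{thm:main}
Let $S$ be a finite set of primes. Call a prime $p$ exceptional if
\begin{equation}
x^{p}+y^{p}=Cz^{p}\label{eq:fermat}
\end{equation}
holds for some integers $x,y,z,C$ such that $\gcd(x,y)=1$, $|xy|>1$, and all
prime factors of $C$ lie in $S$. Then the number of exceptional primes $p\leq X$ is
\[
O_{S}\left(\frac{X(\log\log X)^{2}}{(\log X)^{2}}\right).
\]
In particular, for every nonzero integer $C$ there is a set of primes $p$ of
density one for which all rational solutions of \eqref{eq:fermat} satisfy $xy(x^{2}-y^{2})=0$.
\end{thm}

Put $f:=1/(1-T)$ and $\theta:=T\,d/dT$. The Eulerian polynomials
$A_{n}\in\mathbb{Z}[T]$ are defined by $\theta^{n}f=TA_{n}(T)/(1-T)^{n+1}$ for
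$n\geq1$. Kummer's congruences for an element $t\in\mathbb{F}_{p}$ are
\begin{equation}
B_{p-k}A_{k-1}(t)=0\qquad(k=3,5,\dots,p-2).\label{eq:kummer}
\end{equation}
They always have the solution $t=-1$. Theorem \ref{thm:main} is deduced from the
first of the next two theorems, which in turn is deduced from the second.

\begin{thm}[Kummer's congruences for almost all primes]\label{thm:kummer}
The number of primes $5\leq p\leq X$ for which \eqref{eq:kummer} has a solution
$t\neq-1$ is $O(X^{15/16})$.
\end{thm}

\begin{thm}[Non-vanishing of weighted sums]\label{thm:nonvanishing}
Let $s\geq2$ be an integer and let $X\geq300s^{2}$. There are at most $8X/s$
primes $p\leq X$ such that $W_{p}(k)=0$ for all odd $k$ with $s\leq k<24s$.
\end{thm}

Equation \eqref{eq:fermat} was studied with cyclotomic methods by D\'enes
\cite{Denes}. The modular method solves it for all large $p$ when $C$ is
special, for example when $C=1$ \cite{Wiles}, when $C$ is a power of $2$
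\cite{Ribet2,DM}, and when $C$ is a power of an odd prime that is neither a Fermat
nor a Mersenne prime \cite{Serre2}. For general $C$ that method is obstructed by
elliptic curves with rational $2$-torsion and good reduction outside $2C$. The
closest general result known to us is due to Halberstadt and Kraus \cite{HK},
who treat $ax^{p}+by^{p}+cz^{p}=0$ with $abc$ odd for a set of exponents of
positive density.

Terjanian \cite{Terjanian} conjectured that Kummer's system never has a
nontrivial solution. Recently Matsusaka \cite{Matsusaka} proved that one of
$B_{p-3}$ and $B_{p-5}$ is nonzero modulo infinitely many $p$, and Bachmann
\cite{Bachmann} proved this for $B_{p-3}$. By \cite{Quarter}, $p\nmid B_{p-3}$
for more than a quarter of all primes, and since $A_{2}=T+1$, this settles
\eqref{eq:kummer} for those primes. Theorem \ref{thm:nonvanishing} reaches almost
all primes by letting $k$ grow; it says nothing about a fixed $k$. Likewise, we
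do not prove that the exceptional set in Theorem \ref{thm:main} is finite.

The use of many small $k$ in \eqref{eq:kummer} goes back to Krasner (see
\cite{Ribenboim}). Theorem \ref{thm:nonvanishing} is a relative of the theorem of
Ball and Rivoal \cite{BR} on odd zeta values. From Fischler's refinement
\cite{Fischler} we borrow the combination of high derivatives, powers of a
logarithm, and a zero estimate of Shidlovsky type.

Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:nonvanishing},
\ref{thm:kummer} and \ref{thm:main}, in that order. Section \ref{sec:conj}
records two conjectures.

\section{\label{sec:proof}Proof of the main theorem}

To prove Theorem \ref{thm:nonvanishing}, we construct an integer matrix that has
full rank over $\mathbb{Q}$ but loses half of its rank modulo every large prime
counted by the theorem.

\subsection{A linear functional attached to the weighted sums}

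Since $\theta f^{j}=j(f^{j+1}-f^{j})$, the function $\theta^{n}f$ is a
polynomial in $f$ of degree $n+1$ with integer coefficients and no constant term, and
\begin{equation}
(j-1)!\,f^{j}=(\theta+1)\cdots(\theta+j-1)f\qquad(j\geq1).\label{eq:powers}
\end{equation}
Put $c_{n}:=(\theta^{n}f)(-1)$, so that
\[
\frac{1}{1+e^{w}}=\sum_{n\geq0}c_{n}\frac{w^{n}}{n!},\qquad c_{n}=\frac{(1-2^{n+1})B_{n+1}}{n+1}\quad(n\geq1).
\]
We have $2^{n+1}c_{n}\in\mathbb{Z}$, and $c_{n}=0$ for even $n\geq2$. Cauchy's
estimate on $|w|=1$ gives $|c_{n}|\leq n!$. Let $p$ be an odd prime. The
derivations $\theta^{p}$ and $\theta$ of $\mathbb{F}_{p}(T)$ agree on $T$, so they
are equal. From this and \eqref{eq:W} we obtain, modulo $p$,
\begin{equation}
c_{p-1+n}\equiv c_{n}\quad(n\geq1),\qquad c_{p-1-k}\equiv-2^{-k}W_{p}(k)\quad(k=3,5,\dots,p-2).\label{eq:c}
\end{equation}

Let $u$ be a second variable. We regard elements of $f\mathbb{Q}[f,u]$ as
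functions $H(T,u)$. This space has the basis $u^{a}\theta^{m}f$ ($a,m\geq0$), and
we define linear functionals $\Lambda$ and $\Xi_{k}$ ($k\geq0$) on it by
\begin{align*}
\Lambda(u^{a}\theta^{m}f) & :=\begin{cases}
(-1)^{a}a!\,c_{m-a} & m>a,\\
0 & m\leq a,
\end{cases} &
\Xi_{k}(u^{a}\theta^{m}f) & :=\begin{cases}
(-1)^{a}a! & a-m=k,\\
0 & a-m\neq k.
\end{cases}
\end{align*}
We also put
\[
\kappa(v):=\frac{d}{dv}\frac{1}{1+e^{v}}=-\frac{e^{v}}{(1+e^{v})^{2}}.
\]

\begin{lem}\label{lem:functional}
For $H\in f\mathbb{Q}[f,u]$,
\begin{align}
\Lambda(H) & =\Res_{w=0}\left(\int_{0}^{w}H(e^{w},w-v)\kappa(v)\,dv\right)dw,\label{eq:Lambda}\\
\Xi_{k}(H) & =(-1)^{k+1}\Res_{w=0}\,(\partial_{u}^{k}H)(e^{w},w)\,dw.\label{eq:Xi}
\end{align}
If $M\geq2$, $1\leq j\leq M$ and $a\geq0$, then $2^{M}M!\,\Lambda(u^{a}f^{j})$ is
an integer of absolute value at most $M^{2M}$.
\end{lem}

\begin{proof}
We have $(\theta^{m}f)(e^{w})=(-1)^{m+1}m!\,w^{-m-1}+O(1)$ and
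\[
\int_{0}^{w}(w-v)^{a}\kappa(v)\,dv=a!\sum_{n\geq1}c_{n}\frac{w^{a+n}}{(a+n)!}.
\]
Only odd $n$ contribute to the last sum. These two expansions give
\eqref{eq:Lambda} and \eqref{eq:Xi} for $H=u^{a}\theta^{m}f$, hence for all $H$.

By \eqref{eq:powers}, $(j-1)!f^{j}=\sum_{m<j}e_{m}\theta^{m}f$ with nonnegative
integers $e_{m}$ whose sum is $j!$. This proves the integrality. For $a<m<j$ we
have $a!|c_{m-a}|\leq m!\leq(j-1)!$, so $|\Lambda(u^{a}f^{j})|\leq j!$. Finally,
$2^{M}(M!)^{2}\leq M^{2M}$.
\end{proof}

Until the end of the proof of Theorem \ref{thm:nonvanishing}, we fix integers
\[
s\geq2,\qquad h:=12s,\qquad N\geq8h,\qquad M:=3N.
\]
Let $L$ be the integer matrix with entries $2^{M}M!\,\Lambda(FG)$, where the rows
and the columns are indexed respectively by
\[
F=u^{a}f^{j}\quad(0\leq a<h,\ 1\leq j\leq N),\qquad G=u^{b}f^{j'}\quad(0\leq b<h,\ 0\leq j'\leq2N).
\]
A linear combination of the row indices has the form $f^{N}P(T,u)$, where $P$ is a
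polynomial with $\deg_{T}P<N$ and $\deg_{u}P<h$.

\subsection{The rank over $\mathbb{Q}$}

\begin{lem}\label{lem:rankQ}
The matrix $L$ has rank $hN$.
\end{lem}

\begin{proof}
Suppose that the rows are dependent. Then some $P\neq0$ as above satisfies
$\Lambda(u^{b}f^{m}P)=0$ for $0\leq b<h$ and $N\leq m\leq M$. Put $T=e^{w}$ and
\[
R_{b}:=\int_{0}^{w}P(T,w-v)(w-v)^{b}\kappa(v)\,dv.
\]
By \eqref{eq:Lambda}, the Taylor coefficients of $R_{b}/T$ at $T=1$ vanish in
degrees $N-1,\dots,M-1$. Hence $R_{b}=Q_{b}(T)+O(w^{M})$ for a polynomial $Q_{b}$
of degree less than $N$. For $q\in\mathbb{C}[v]$ of degree less than $h$, write
$q(w-u)=\sum_{b}q_{b}(w)u^{b}$ and put
\[
I_{q}:=\sum_{b}q_{b}(w)(R_{b}-Q_{b})=\int_{0}^{w}P(T,w-v)q(v)\kappa(v)\,dv-\sum_{b}q_{b}(w)Q_{b}(T).
\]
Then $I_{q}=O(w^{M})$.

We claim that $I_{v},I_{v^{2}},\dots,I_{v^{h-1}}$ are linearly independent. Suppose
that $I_{q}=0$ and $q(0)=0$. At each $v_{0}\in\pi i+2\pi i\mathbb{Z}$ we have
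$\kappa(v)=(v-v_{0})^{-2}+O(1)$. Continuing $I_{q}$ in the $w$-plane around
$v_{0}$, we find that $\partial_{v}\bigl(P(e^{w},w-v)q(v)\bigr)$ vanishes at
$v=v_{0}$. There are infinitely many $v_{0}$, so the polynomial
$P(e^{w},w-v)q(v)$ in $v$ is constant, and it is zero because $q(0)=0$. As
$P\neq0$, we get $q=0$, which proves the claim.

Let $V_{0}$ be the $\mathbb{C}$-span of the functions $P(T,w-c)$ with
$c\in\mathbb{C}$, and let $V$ be the span of $V_{0}$ and all the $I_{q}$. Then
$r:=\dim V\leq2h$. Viewed as germs at $T=1$, the elements of $V$ can be continued
along every path in $\mathbb{C}\setminus\{0,-1\}$. A loop based at $T=1$ lifts to a
path $\gamma$ in the $w$-plane from $0$ to some $\omega\in2\pi i\mathbb{Z}$.
Continuation along it takes $P(T,w-c)$ to $P(T,w+\omega-c)$, and takes $I_{q}$ to
\[
I_{q(v+\omega)}+\int_{\gamma}P(T,w+\omega-v)q(v)\kappa(v)\,dv\in I_{q(v+\omega)}+V_{0}.
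\]
Thus the monodromy preserves $V$ and acts unipotently. Extend
$I_{v},\dots,I_{v^{h-1}}$ to a basis $g_{1},\dots,g_{r}$ of $V$. The Wronskian
\[
\Omega:=\det(\theta^{\nu}g_{\mu})_{0\leq\nu<r,\ 1\leq\mu\leq r}
\]
is then a nonzero single-valued holomorphic function on $\mathbb{C}\setminus\{0,-1\}$.

Every $g\in V$ is a linear combination of $1$ and the integrals
$\int_{0}^{w}v^{e}\kappa(v)\,dv$, with coefficients in $\mathbb{C}[T,w]$ of degree
less than $N$ in $T$. Hence, in the strip $|\operatorname{Im}w|<\pi$ and for some
constant $D$,
\[
\theta^{\nu}g=\begin{cases}
O(|w|^{D}) & T\to0,\\
O(|T|^{N-1}|w|^{D}) & T\to\infty,\\
O(|T+1|^{-\nu-1}) & T\to-1.
\end{cases}
\]
It follows that $(1+T)^{r(r+1)/2}\Omega$ is a polynomial of degree at most
\[
r(N-1)+\frac{r(r+1)}{2}\leq2hN+2h^{2}.
\]
On the other hand, $h-1$ columns of the Wronskian vanish at $T=1$ to order at
least $M-2h$. Therefore $(h-1)(3N-2h)\leq2hN+2h^{2}$, and so $(h-3)N\leq4h^{2}$.
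This is impossible, because $N\geq8h$ and $h\geq24$.
\end{proof}

\subsection{The rank modulo $p$}

\begin{lem}\label{lem:rankp}
Let $p>M$ be a prime such that $W_{p}(k)=0$ for all odd $k$ with $s\leq k<24s$.
Then the rank of $L$ modulo $p$ is at most $p+sM$.
\end{lem}

\begin{proof}
The coefficients of $f(-e^{u})$ up to $u^{p-1}$ are $p$-integral, so
$H\mapsto H(-e^{u},u)$ defines a ring homomorphism
$\phi\colon\mathbb{Z}_{(p)}[f,u]\to\mathbb{F}_{p}[u]/(u^{p})$. Let $\Lambda_{p}(H)$
be the coefficient of $u^{p-1}$ in $-\phi(H)$. The matrix $(\Lambda_{p}(FG))$ has
rank at most $p$, since each row depends linearly on $\phi(F)$.

Let $a\leq2h-2$. By Wilson's theorem,
\[
\Lambda_{p}(u^{a}\theta^{m}f)\equiv-\frac{c_{p-1+m-a}}{(p-1-a)!}\equiv(-1)^{a}a!\,c_{p-1+m-a}\pmod p.
\]
For $s\leq k\leq2h-2$ we have $c_{p-1-k}\equiv0$: for odd $k$ this follows from the
hypothesis and \eqref{eq:c}, and for even $k$ the number itself is zero. Together
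with the first congruence in \eqref{eq:c}, this gives
\[
\Lambda(H)\equiv\Lambda_{p}(H)-\sum_{k=0}^{s-1}c_{p-1-k}\,\Xi_{k}(H)\pmod p
\]
for $H=u^{a}\theta^{m}f$. By \eqref{eq:powers} and $p>M$, the same holds for all
the products $H=FG$, and every term is $p$-integral.

By \eqref{eq:Xi} and the Leibniz rule, $\Xi_{k}(f^{N}PG)=0$ for all $k<s$ and all
column indices $G$, provided that
\[
(\partial_{u}^{e}P)(e^{w},w)=O(w^{M})\qquad(0\leq e<s).
\]
These are $sM$ linear conditions on $P$. Hence the matrix
$\bigl(\sum_{k<s}c_{p-1-k}\Xi_{k}(FG)\bigr)$ has rank at most $sM$ over
$\mathbb{Q}$, and so also modulo $p$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
Take $N=\lceil X/(3s)\rceil$, so that $N\geq100s\geq8h$, and put $n=hN$. By Lemma
\ref{lem:rankQ}, $L$ has a nonzero minor $\Delta$ of size $n$. Since $n\leq M^{2}$,
Lemma \ref{lem:functional} gives $|\Delta|\leq n^{n}M^{2Mn}\leq M^{3Mn}$.

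Let $p>M$ be one of the primes to be counted. We have $p\leq X\leq sM=n/4$, so $L$
has rank at most $n/2$ modulo $p$ by Lemma \ref{lem:rankp}. Thus $p^{n/2}$ divides
$\Delta$. There are therefore at most $6M$ such primes. Allowing for the primes up
to $M$, the total is at most $7M\leq7(X/s+3)\leq8X/s$.
\end{proof}

\subsection{Common roots of Eulerian polynomials}

We use the following classical facts (see \cite{Petersen}). The polynomial $A_{n}$
is monic and palindromic of degree $n-1$. Its coefficients are positive and add up
to $n!$. Its roots are real and negative, and they add up to $-(2^{n}-n-1)$.

\begin{lem}\label{lem:roots}
Let $K$ be a sufficiently large integer, and let $\tau\neq-1$ be a complex root of
$A_{1}\cdots A_{K}$. Then there is a power $s$ of $24$ with $K^{3}\leq s\leq K^{6}$
such that $A_{k-1}(\tau)\neq0$ for all odd $k$ with $s\leq k<24s$.
\end{lem}

\begin{proof}
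Write $\tau=-e^{\lambda}$ with $\lambda$ real. The facts above give
$|\tau|^{\pm1}\leq2^{K}$. Moreover, $\tau+1$ is a nonzero root of an integer
polynomial $A_{n}(T-1)$, $n\leq K$, whose coefficients have absolute values adding
up to at most $2^{K}K!$. Hence $|\tau+1|\geq(2^{K}K!)^{-1}$, and
\begin{equation}
e^{-K^{2}}\leq|\lambda|\leq K.\label{eq:lambda}
\end{equation}
For odd $m\geq1$, write $\lambda+\pi im=r_{m}e^{i\varphi_{m}}$ with $r_{m}>0$ and
$0<\varphi_{m}<\pi$. For $k\geq2$, the expansion
$(\theta^{k-1}f)(e^{w})=(k-1)!\sum_{n\in\mathbb{Z}}(2\pi in-w)^{-k}$ shows that
$A_{k-1}(\tau)=0$ if and only if
\begin{equation}
\sum_{m=1,3,5,\dots}r_{m}^{-k}\cos k\varphi_{m}=0.\label{eq:cos}
\end{equation}
Put $\eta:=\log(r_{3}/r_{1})$. Then $K^{-2}\leq\eta\leq\log3$ by \eqref{eq:lambda}.
Also $\log(r_{5}/r_{3})\geq\eta/3$, because $(Y+25)^{3}(Y+1)\geq(Y+9)^{4}$ for
$Y\geq0$. For $k\geq K^{3}$ we have $\eta k\geq K$, and hence
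\begin{equation}
\sum_{\substack{m'>m\\ m'\text{ odd}}}\left(\frac{r_{m}}{r_{m'}}\right)^{k}\leq r_{3}^{2}\,e^{-\eta(k-2)/3}\leq e^{-\eta k/4}\qquad(m=1,3).\label{eq:tail}
\end{equation}

Suppose that the lemma is false for $\tau$. Then \eqref{eq:cos} holds for odd
integers $k_{1}<\cdots<k_{J}$ with
\[
K^{3}\leq k_{1}<576K^{3},\qquad k_{\nu+1}<576k_{\nu},\qquad K^{6}/24<k_{J}<24K^{6}.
\]
We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] If $\varphi$ is real and $|\cos k_{\nu}\varphi|\leq e^{-\eta k_{\nu}/5}$
for $1\leq\nu\leq l$, then there is a real $\psi$ with
$|\varphi-\psi|\leq e^{-\eta k_{l}/5}$ and $\cos k_{\nu}\psi=0$ for $1\leq\nu\leq l$.
\end{itemize}
Indeed, let $\psi_{\nu}$ be a solution of $\cos k_{\nu}\psi=0$ nearest to $\varphi$.
Then $|\varphi-\psi_{\nu}|\leq e^{-\eta k_{\nu}/5}\leq e^{-K/5}$. The difference
$\psi_{\nu}-\psi_{\nu+1}$ is an integer multiple of $\pi/(2k_{\nu}k_{\nu+1})$, so it
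is zero. Thus all the $\psi_{\nu}$ coincide.

By \eqref{eq:cos} and \eqref{eq:tail}, we may apply $(*)$ to $\varphi_{1}$ with
$l=J$. Call the result $\psi$. Now let $l$ be the largest index with
$k_{l}\leq k_{J}/10$, so that $k_{l}>k_{J}/5760$. For $\nu\leq l$ we have
$|\cos k_{\nu}\varphi_{1}|\leq k_{\nu}|\varphi_{1}-\psi|\leq k_{\nu}e^{-2\eta k_{\nu}}$.
Using \eqref{eq:cos} and \eqref{eq:tail} again,
\[
|\cos k_{\nu}\varphi_{3}|\leq e^{\eta k_{\nu}}|\cos k_{\nu}\varphi_{1}|+e^{-\eta k_{\nu}/4}\leq e^{-\eta k_{\nu}/5}.
\]
So $(*)$ applies to $\varphi_{3}$ and yields a number $\psi'$. Both
$|\varphi_{1}-\psi|$ and $|\varphi_{3}-\psi'|$ are at most $e^{-cK^{4}}$, with an
absolute constant $c>0$.

Since $k_{1}$ is odd, $\xi:=-e^{2i\psi}$ and $\xi':=-e^{2i\psi'}$ are $k_{1}$-th
roots of unity. Consider
\[
\beta:=(1-\xi)(1+\xi')-3(1+\xi)(1-\xi').
\]
This expression vanishes if $\psi,\psi'$ are replaced by $\varphi_{1},\varphi_{3}$,
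because $\cot\varphi_{1}=3\cot\varphi_{3}$. Hence $\beta=O(e^{-cK^{4}})$. But $\beta$
is an algebraic integer of degree less than $576K^{3}$ whose conjugates have
absolute value at most $16$. Its norm is therefore less than $1$ in absolute value,
and $\beta=0$. As $1+\xi'$ divides $1+(\xi')^{k_{1}}=2$, it follows that $(1-\xi)/3$
is an algebraic integer. Its conjugates have absolute value at most $2/3$, so
$\xi=1$. Then $\cos\psi=0$ and $|\lambda|/r_{1}=|\cos\varphi_{1}|\leq e^{-cK^{4}}$,
which contradicts \eqref{eq:lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
Let $X$ be large, and put $K=\lfloor X^{1/16}\rfloor$ and
$s_{0}=\lfloor K/24\rfloor$. We discard the following primes $p\leq X$:
\begin{enumerate}
\item those with $p\leq24K^{6}$;
\item those counted by Theorem \ref{thm:nonvanishing} for $s=s_{0}$, or for a power
$s$ of $24$ in $[K^{3},K^{6}]$;
\item those dividing a nonzero resultant of $Q$ and $A_{k-1}$, where $Q$ is a monic
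irreducible factor of $A_{1}\cdots A_{K}$ in $\mathbb{Z}[T]$ and $2\leq k<24K^{6}$.
\end{enumerate}
Since $300K^{12}\leq X$, there are $O(X/K)$ primes of the second kind. The polynomial
$A_{1}\cdots A_{K}$ has at most $K^{2}$ roots $\tau$, and each satisfies
$|A_{k-1}(\tau)|\leq k!\,2^{Kk}=e^{O(K^{7})}$. So the product of the resultants in
(3) has absolute value $e^{O(K^{15})}$, and there are $O(K^{15})$ primes of the third
kind. In all we have discarded $O(X^{15/16})$ primes.

Let $p$ be a remaining prime and $t$ a solution of \eqref{eq:kummer}. By (2) and
\eqref{eq:W}, we have $p\nmid B_{p-k}$ for some odd $k$ with $s_{0}\leq k<K$. Hence
$A_{k-1}(t)=0$, and $Q(t)=0$ for some $Q$ as in (3). Suppose that $Q\neq T+1$. Let
$\tau$ be a complex root of $Q$, and choose $s$ by Lemma \ref{lem:roots}. By (2)
again, $A_{k'-1}(t)=0$ for some odd $k'$ with $s\leq k'<24s$. Thus $p$ divides the
resultant of $Q$ and $A_{k'-1}$. This resultant is nonzero, because $Q$ is irreducible
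and $A_{k'-1}(\tau)\neq0$, so we contradict (3). Therefore $Q=T+1$ and $t=-1$.
\end{proof}

\subsection{Completion of the proof}

The next lemma is Kummer's criterion (see \cite{Ribenboim}). We include its proof,
since it is usually stated only for Fermat's own equation.

\begin{lem}\label{lem:criterion}
Let $p\geq5$ be a prime and let $x,y$ be coprime integers with $p\nmid xy(x+y)$. If
$(x^{p}+y^{p})/(x+y)$ is a $p$-th power, then $t=-y/x\in\mathbb{F}_{p}$ satisfies
\eqref{eq:kummer}.
\end{lem}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity and let $\sigma_{a}(\zeta)=\zeta^{a}$.
The ideals $(x+\zeta^{a}y)$, $0<a<p$, of $\mathbb{Z}[\zeta]$ are pairwise coprime and
prime to $p$. Hence $(x+\zeta y)=\mathfrak{a}^{p}$ for an ideal $\mathfrak{a}$.

Let $k$ be odd with $3\leq k\leq p-2$ and $p\nmid B_{p-k}$. By Herbrand's theorem
\cite[Theorem 6.17]{Washington}, the $p$-torsion of the class group has no nonzero
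element on which every $\sigma_{a}$ acts as $a^{k}$. So it is killed by
$\Theta:=\sum_{0<a<p}a^{p-1-k}\sigma_{a}$, and
\[
(x+\zeta y)^{\Theta}=\zeta^{j}\varepsilon\alpha^{p}
\]
with $j\in\mathbb{Z}$, a real unit $\varepsilon$, and $\alpha\in\mathbb{Z}[\zeta]$
prime to $p$.

Identify $\mathbb{Z}[\zeta]/(p)$ with $\mathbb{F}_{p}[v]/(v^{p-1})$ by
$\zeta\mapsto e^{v}$. For a unit $g$ of this ring, let $\delta(g)$ be the coefficient
of $v^{k}$ in $\log(g/g(0))$. Then $\delta$ is a homomorphism to $\mathbb{F}_{p}$ with
$\delta(\sigma_{a}g)=a^{k}\delta(g)$. It kills $\zeta$ and $\alpha^{p}$, and it kills
$\varepsilon$ because $k$ is odd. Therefore
\[
0=\delta\bigl((x+\zeta y)^{\Theta}\bigr)=-\delta(1-te^{v})=\frac{tA_{k-1}(t)}{k!\,(1-t)^{k}},
\]
and $A_{k-1}(t)=0$.
\end{proof}

Theorem \ref{thm:kummer} and Lemma \ref{lem:criterion} leave the cases $p\mid xy(x+y)$
and $p\mid x-y$. For these we use three known results on an elliptic curve $E$ over
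$\mathbb{Q}$. We write $a_{\ell}$ for traces of Frobenius and for Hecke eigenvalues.

\begin{itemize}
\item[(A)] (\cite{Mazur,Wiles,BCDT,Ribet1,KO}; see \cite[Section 15.2]{Cohen}.) Let
$p>163$ be a prime. Let $N_{0}$ be the conductor of $E$ divided by those primes of
multiplicative reduction at which the valuation of the minimal discriminant is a
multiple of $p$. Then there are a newform $g$ of weight $2$ on $\Gamma_{0}(N_{0})$
and a prime $\mathfrak{P}\mid p$ of its coefficient field such that, for every prime
$\ell\nmid pN_{0}$, we have modulo $\mathfrak{P}$
\[
a_{\ell}(g)\equiv\begin{cases}
a_{\ell}(E) & \text{if \(E\) has good reduction at \(\ell\)},\\
\pm(\ell+1) & \text{otherwise.}
\end{cases}
\]
If $g$ has rational coefficients and $p\nmid N_{0}$, this also holds for $\ell=p$.
\item[(B)] (\cite[Theorem 8.1]{DM} in the nonsplit case, \cite{BP} in the split case.)
Suppose that $E$ has a rational point of order $2$, that $p$ exceeds an absolute
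constant, and that the image of Galois in $\operatorname{Aut}E[p]$ is the normalizer
of a Cartan subgroup. Then $j(E)\in\mathbb{Z}[1/p]$.
\item[(C)] (\cite{Elkies,Zywina}.) Suppose that $E$ has no complex multiplication. The
number of primes $p\leq X$ of good reduction for which $a_{p}(E)=0$ or
$\mathbb{Q}(\sqrt{a_{p}(E)^{2}-4p})=\mathbb{Q}(i)$ is
$O_{E}(X(\log\log X)^{2}/(\log X)^{2})$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $2\in S$, and we consider only exceptional primes
$p>\max(163,\max S)$. For each of them choose a solution as in the theorem, and form
the Frey curve
\[
E\colon V^{2}=U(U-x^{p})(U+y^{p}).
\]
The integers $x$, $y$ and $x^{p}+y^{p}$ are nonzero and pairwise coprime. At an odd
prime $\ell$ this model is minimal, with discriminant $16(xy)^{2p}(Cz^{p})^{2}$. The
reduction at $\ell$ is multiplicative if $\ell\mid xy(x^{p}+y^{p})$, and good
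otherwise. So (A) provides a newform $g$ whose level divides
$2^{7}\prod_{\ell\in S}\ell$. There are finitely many such newforms. It therefore
suffices to fix $g$ and to bound the set $\mathcal{P}$ of primes that lead to it. We
may assume that $\mathcal{P}$ is infinite.

Fix a prime $\ell\notin S$. Each $E$ has a rational point of order $2$. So by (A), for
every $p\in\mathcal{P}\setminus\{\ell\}$, the number $a_{\ell}(g)$ is congruent modulo
a prime above $p$ to an even integer of absolute value at most $\ell+1$. One of these
integers occurs for infinitely many $p$, and $a_{\ell}(g)$ is equal to it. Thus $g$ has
rational coefficients and belongs to an elliptic curve $E'$ over $\mathbb{Q}$, and
$a_{\ell}(E')$ is even for all $\ell\notin S$.

Let $p\in\mathcal{P}$. If $E$ had multiplicative reduction at $p$, then (A) would give
$a_{p}(E')\equiv\pm1\pmod p$. Hasse's bound would force $a_{p}(E')=\pm1$, which is odd.
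Hence $E$ has good reduction at $p$, and (A) and Hasse's bound give
\begin{equation}
p\nmid xy(x+y),\qquad a_{p}(E')=a_{p}(E).\label{eq:good}
\end{equation}

Next we show that $E'$ has no complex multiplication. The Galois modules $E[p]$ and
$E'[p]$ are irreducible \cite{Mazur} and have the same traces, so they are isomorphic.
If $E'$ had complex multiplication, their image would be the normalizer of a Cartan
subgroup for all large $p\in\mathcal{P}$ \cite[Section 4.5]{Serre1}. By (B) and
\eqref{eq:good}, no odd prime would then divide $xy(x^{p}+y^{p})$. So two of the
integers $x$, $y$, $x^{p}+y^{p}$ would be $\pm1$, which is impossible when $|xy|>1$.

Again let $p\in\mathcal{P}$. Since $p\nmid x+y$, every prime factor of
$(x^{p}+y^{p})/(x+y)$ is prime to $x+y$ and congruent to $1$ modulo $p$. In particular
it lies outside $S$. By \eqref{eq:fermat}, this quotient is a $p$-th power, and Lemma
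\ref{lem:criterion} applies. By Theorem \ref{thm:kummer}, we have $x\equiv y\pmod p$
for all but $O(X^{15/16})$ of the primes $p\leq X$ in $\mathcal{P}$.

If $x\equiv y\pmod p$, the reduction of $E$ at $p$ is $V^{2}=U^{3}-x^{2}U$. This curve
has trace zero when $p\equiv3\pmod4$, and its Frobenius generates $\mathbb{Q}(i)$ when
$p\equiv1\pmod4$. By \eqref{eq:good}, $p$ is then one of the primes counted in (C) for
the fixed curve $E'$. This proves the asserted bound.

For the last statement of the theorem, let $S$ be the set of prime factors of $C$.
Scale a rational solution with $xy(x^{2}-y^{2})\neq0$ so that $x$ and $y$ are coprime
integers. Then $|xy|>1$, and every prime outside $S$ occurs in $x^{p}+y^{p}$ with an
exponent divisible by $p$. So $p$ is exceptional.
\end{proof}

\section{\label{sec:conj}Further conjectures}

If the residues $W_{p}(k)$ for distinct odd $k$ behave like independent uniform random
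variables, then two given ones vanish together with probability $p^{-2}$. This suggests
a statement much stronger than Theorem \ref{thm:nonvanishing}.

\begin{conjecture}\label{conj:three}
For every sufficiently large prime $p$, at most one of $W_{p}(3)$, $W_{p}(5)$ and
$W_{p}(7)$ is zero.
\end{conjecture}

The next statement is a weak form of the asymptotic Fermat conjecture, and it follows
from the $abc$ conjecture.

\begin{conjecture}\label{conj:abc}
Let $a,b,c$ be nonzero integers. For all primes $p$ outside a set of density zero, every
solution of $ax^{p}+by^{p}+cz^{p}=0$ in integers with $\gcd(x,y,z)=1$ satisfies
$|xyz|\leq1$.
\end{conjecture}

\begin{rem}
Conjecture \ref{conj:three} would make the set of primes in Theorem \ref{thm:kummer}
finite, because any two of $A_{2}$, $A_{4}$ and $A_{6}$ have greatest common divisor
$T+1$. Theorem \ref{thm:main} proves Conjecture \ref{conj:abc} when two of $|a|$, $|b|$,
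$|c|$ are equal. In the remaining cases $ax^{p}+by^{p}$ does not split over
$\mathbb{Q}(\zeta)$ for large $p$, and we have no substitute for Lemma \ref{lem:criterion}.
\end{rem}

\end{document}
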